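\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\ddb}{i\partial\overline{\partial}}
\DeclareMathOperator{\tr}{tr}

\title{Chern-Ricci flat balanced metrics on small resolutions, without gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Giusti and Spotti that every small resolution of a nodal Kähler Calabi-Yau threefold carries a Chern-Ricci flat balanced metric in the class of the singular Calabi-Yau metric. We lower the volume form of an explicit balanced metric, using the maximum principle, standard Schauder theory and the contraction principle. The lowering works on any compact balanced manifold of dimension at least three.
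\end{abstract}

\maketitle

\section*{Introduction}

A Calabi-Yau threefold with ordinary double points sits in the middle of a conifold transition, the operation that Reid \cite{R} proposed for connecting Calabi-Yau threefolds to one another. Neither its smoothings nor its small resolutions need be Kähler. One therefore looks on them for \emph{balanced} metrics, that is, Hermitian metrics with $d\omega^{n-1}=0$, where $n$ is the complex dimension. Fu, Li and Yau \cite{FLY} constructed such metrics on smoothings. Those which are also Chern-Ricci flat are of special interest, because they satisfy the conformally balanced equation of the Hull-Strominger system.

For small resolutions, Giusti and Spotti \cite{GS1} obtained the result below, of which we give a new proof.

\begin{theorem*}
Let $\tilde M$ be a nodal Kähler Calabi-Yau threefold with singular Calabi-Yau metric $\tilde\omega$, and let $p:M\to\tilde M$ be a compact small resolution, Kähler or not. For every small $\varepsilon>0$ there are on $M$ a balanced metric $\omega=\omega_\varepsilon$ and a Chern-Ricci flat balanced metric $\hat\omega$ with
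\[
[\hat\omega^2]=[\omega^2]=[p^*\tilde\omega^2]\in H^{2,2}_{BC}(M,\mathbb R).
\]
This class is nef: as $\varepsilon\to0$, the forms $\omega^2$ converge smoothly to a semipositive representative of it.
\end{theorem*}

The proof in \cite{GS1} glues the Candelas-de la Ossa metric \cite{CO} to $\tilde\omega$. It relies on the conical asymptotics of $\tilde\omega$ (the theorem of Hein and Sun \cite{HS}, as extended by Zhang), on a refined estimate of the volume in the neck, and on the weighted analysis of \cite{GS2}. We need none of these, because we do not start from an approximate solution. We show instead that \emph{every} volume form pointwise smaller than $\omega^3$ is attained in the balanced class of $\omega$, and then take a small multiple of the Calabi-Yau volume form.

The mechanism is as follows. A trace-free oscillation of $\omega^2$ with amplitude $\delta\sqrt{qw}$, where $q\ge0$ is a cut-off function, changes the determinant by about $-\delta^2qw$. Adding $\delta^2\ddb(w\omega)$ changes it by about $\delta^2\Delta w$. If the same unknown $w$ is used in both places, the equation becomes a small perturbation of the linear equation $(q-\Delta)w=g$, to which the maximum principle applies.

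Each of the two deformations has been used before. The second is the ansatz of \cite{GS1,GS2}, a special case of the deformation of Fu, Wang and Wu \cite{FWW}. The first is a version of Nash's twist \cite{N}. That it lowers the volume was exploited by H.~Wang \cite[Lemma 3.3]{W}, who localized the examples on tori of \cite{FWW}; his is the closest work we know. Wang's lemma gives inequalities for the volume form, and he passes to exact solutions on Kähler manifolds through the theorem of Tosatti and Weinkove \cite{TW}. That theorem and its extensions \cite{STW,Ge} require an auxiliary metric $\omega'$ with $\ddb\,\omega'^{\,n-2}\le0$. What we add is the coupling of the two deformations, which yields exact solutions with no such hypothesis.

Section \ref{start} writes down the metric $\omega$. Section \ref{lower} lowers its volume form and concludes the proof.

\section{The starting metric}\label{start}

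We take singular Calabi-Yau metrics in their usual sense \cite{EGZ,HS}. Thus $\tilde\omega=\tilde\theta+\ddb\tilde\varphi$ is a positive current which is a Ricci-flat Kähler metric on the regular part, $\tilde\varphi$ is bounded, and $\tilde\theta$ is a Kähler form on $\tilde M$, that is, the restriction of a Kähler form under local embeddings in $\mathbb C^N$. Let $E\subset M$ be the union of the exceptional curves, and put $\theta=p^*\tilde\theta$ and $\varphi=\tilde\varphi\circ p$. The form $\theta$ is smooth, closed, semipositive, and positive off $E$.

Since $\varphi$ is bounded, the powers of $p^*\tilde\omega$ are closed currents with no mass on $E$ \cite{BT}, and $p^*\tilde\omega^2=\theta^2+\ddb\big(\varphi(\theta+p^*\tilde\omega)\big)$. Hence
\begin{equation}\label{class}
[p^*\tilde\omega^2]=[\theta^2].
\end{equation}

\begin{proposition}\label{initial}
There is a smooth real $(1,1)$-form $\gamma_0$ on $M$ such that, for all small $\varepsilon>0$, the form $\theta^2+\varepsilon\,\ddb\gamma_0$ is the square of a balanced metric $\omega_\varepsilon$.
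\end{proposition}

The construction is an elementary variant of one in \cite{FLY}; see also \cite{FX}. We use Michelsohn's observation \cite{M} that a positive $(n-1,n-1)$-form is the $(n-1)$-th power of a unique Hermitian metric.

\subsection{The geometry near the exceptional curves}
Near each node, $p$ is the map from $\pi:\mathcal O_{\mathbb P^1}(-1)^{\oplus2}\to\mathbb P^1$ onto $\{Z_1Z_4=Z_2Z_3\}\subset\mathbb C^4$ given by
\[
(z,u,v)\mapsto(u,v,zu,zv),
\]
where $z$ is a coordinate on $\mathbb P^1$ and $u,v$ are fibre coordinates. This covers both small resolutions of the node, up to exchanging $Z_2$ and $Z_3$. On a small neighbourhood $U$ of $E$ set
\[
\rho=|Z|^2=(1+|z|^2)(|u|^2+|v|^2),\qquad \kappa=\ddb\rho,\qquad \eta=\pi^*\omega_{FS}.
\]
The forms $\kappa$ and $\eta$ are closed and semipositive, and $\eta^2=0$. The kernel of $\eta$ is tangent to the fibres of $\pi$, on which $\kappa$ is positive. So for all $a,b>0$ we have $a\kappa+(b/a)\eta>0$, and
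\begin{equation}\label{square}
a^2\kappa^2+2b\,\kappa\wedge\eta=\big(a\kappa+(b/a)\eta\big)^2>0.
\end{equation}

\subsection{Proof of Proposition \ref{initial}}
Fix a neighbourhood $V\Subset U$ of $E$ and a function $\zeta\in C_c^\infty(U)$ equal to $1$ near $\overline V$. Let $\gamma_0=2\zeta\rho\,\eta$. As $\tilde\theta$ is Kähler, $\theta\ge a\kappa$ on $V$ for some $a>0$. By \eqref{square},
\[
\theta^2+\varepsilon\,\ddb\gamma_0\ge a^2\kappa^2+2\varepsilon\,\kappa\wedge\eta>0\qquad\text{on }V
\]
for every $\varepsilon>0$. On the compact set $M\setminus V$ we have $\theta^2>0$, so positivity holds there for small $\varepsilon$. The form is closed, so its square root is balanced. \qed

\section{Lowering the volume form and reaching a Chern-Ricci flat metric}\label{lower}

The Theorem will follow from the next statement, in which the nodes play no role.

\begin{proposition}\label{volume}
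Let $(Y,\omega)$ be a compact Hermitian manifold of dimension $n\ge3$, and let $f>0$ be a smooth function. There are a Hermitian metric $\hat\omega$ and a smooth real $(n-2,n-2)$-form $\gamma$ with
\[
\hat\omega^{n-1}=\omega^{n-1}+\ddb\gamma,\qquad \hat\omega^n=e^{-f}\omega^n.
\]
\end{proposition}

\subsection{Reducing to a small change of volume}
A real $(n-1,n-1)$-form $\Psi$ defines a self-adjoint endomorphism $A(\Psi)=A_\omega(\Psi)$ of $\Lambda^{1,0}$ by
\[
i\,\xi\wedge\overline{\xi'}\wedge\Psi=i\,(A(\Psi)\xi)\wedge\overline{\xi'}\wedge\omega^{n-1},\qquad \xi,\xi'\in\Lambda^{1,0}.
\]
Then $A(\omega^{n-1})=I$, and $\Psi$ is positive exactly when $A(\Psi)$ is. If a metric $\omega'$ has eigenvalues $b_j$ with respect to $\omega$, then $A(\omega'^{\,n-1})$ has eigenvalues $\prod_{k\ne j}b_k$. Therefore
\begin{equation}\label{det}
\det A(\omega'^{\,n-1})=(\omega'^{\,n}/\omega^n)^{n-1}.
\end{equation}
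Also $\tr A(\Psi)=n\,\omega\wedge\Psi/\omega^n$. In particular $\tr A(\ddb w\wedge\omega^{n-2})$ is the Chern Laplacian $\Delta w=\tr_\omega\ddb w$.

\begin{lemma}\label{small}
Given $n\ge3$ and $\Lambda\ge1$, there is $\delta_0=\delta_0(n,\Lambda)>0$ with the following property. Let $(Y,\omega)$ be a compact Hermitian $n$-fold, let $g$ be smooth with $1\le g\le\Lambda$, and let $0<\delta<\delta_0$. Then there is a smooth real $(n-2,n-2)$-form $\gamma$ such that
\[
I+A(\ddb\gamma)>0,\qquad \det\big(I+A(\ddb\gamma)\big)=1-\delta^2g.
\]
\end{lemma}

Since $\delta_0$ does not depend on $\omega$, the lemma can be iterated.

\begin{proof}[Proof of Proposition \ref{volume}]
Let $\Lambda=\max f/\min f$. For a positive integer $N$ put
\[
h=1-e^{-(n-1)f/N},\qquad \delta^2=\min h,\qquad g=h/\delta^2.
\]
The function $1-e^{-s}$ is increasing, concave and zero at $s=0$, so $1\le g\le\Lambda$. Fix $N$ so large that $\delta<\delta_0(n,\Lambda)$. By Lemma \ref{small} and \eqref{det}, the volume form of any Hermitian metric on $Y$ can be multiplied by $e^{-f/N}$ by adding a $\ddb$-exact form to its $(n-1)$-th power. Do this $N$ times, starting from $\omega$.
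\end{proof}

\subsection{Proof of Lemma \ref{small}}
Throughout, $C$ denotes constants depending only on $n$ and $\Lambda$, and $\delta$ is small in terms of $n$ and $\Lambda$ alone. We fix the Hölder exponent $\alpha=1/(4n)$ and write $\omega_0=\sum_j i\,dz_j\wedge d\bar z_j$.

\subsubsection*{Step 1: rescaling}
The statement is unchanged if $\omega$ is replaced by $\mu^2\omega$ with $\mu$ constant. Taking $\mu$ large, we may assume that every $x\in Y$ is the centre of a holomorphic chart onto $\{|z|<10\}$ in which
\begin{equation}\label{flat}
\|\omega-\omega_0\|_{C^3}\le\delta^2,\qquad |dg|\le1.
\end{equation}
Indeed, start from a finite atlas, make an affine change of coordinates so that $z(x)=0$ and $\omega(x)=\omega_0$, and dilate by $\mu$. Both left-hand sides are then $O(1/\mu)$, uniformly in $x$. The number $\mu$ depends on $\omega$, $g$ and $\delta$, but it will not appear again.

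Write $B_r(x)$ for the set $\{|z|<r\}$ in the chart at $x$. By \eqref{flat} these charts are almost isometric. So if $y\in B_3(x)\cap B_3(x')$, the unit ball about $y$ in the first chart lies in $B_5(x')$, and Cauchy's estimates give universal bounds for the derivatives of the coordinate change at $y$. Let $\|\cdot\|_{k,\alpha}$ be the supremum over $x$ of the $C^{k,\alpha}$ norms on $B_1(x)$. By these bounds, using $B_3(x)$ instead changes the norm by at most a factor $C$.

\subsubsection*{Step 2: the linear operator}
Choose a maximal family of pairwise disjoint balls $B_2(x_1),\dots,B_2(x_m)$. Every $B_2(x)$ meets one of them, so the balls $B_5(x_k)$ cover $Y$. Fix a smooth $\chi:\mathbb C^n\to[0,1]$, compactly supported in $\{|z|<2\}$ and equal to $1$ on $\{|z|\le1\}$. Let $q=\chi(z)^2$ on each $B_2(x_k)$ and $q=0$ elsewhere, and set
\[
L=q-\Delta.
\]
We claim that $L:C^{2,\alpha}\to C^{0,\alpha}$ is invertible, with
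\begin{equation}\label{inverse}
\|w\|_{2,\alpha}\le C\|Lw\|_{0,\alpha}.
\end{equation}

Suppose $|Lw|\le1$. Changing the sign of $w$ if necessary, we have $\max|w|=w(x)$ for a point $x$ in some $B_5(x_k)$. In the chart at $x_k$ consider $\psi=e^{2n(36-|z|^2)}$. Since $\sum_j\psi_{j\bar j}=2n^2(2|z|^2-1)\psi$, \eqref{flat} gives $\Delta\psi\ge2$ on $\{1\le|z|\le6\}$. The function $w+\psi$ is larger at $x$ than anywhere on $\{|z|=6\}$, so its maximum over $\{|z|\le6\}$ is attained at an interior point $y$. There
\[
q(y)w(y)\le1+\Delta w(y)\le1-\Delta\psi(y).
\]
If $|z(y)|\ge1$, the right-hand side is negative, and so $w(y)<0$. Otherwise $q(y)=1$, and so $w(y)\le C$. In both cases $w(x)\le w(y)+\psi(y)\le C$.

By homogeneity, $\sup|w|\le C\sup|Lw|$ for every $w$. The interior Schauder estimate \cite[Theorem 6.2]{GT} on the balls $B_1(x)\subset B_3(x)$ now gives \eqref{inverse}. Finally, $L$ is a real scalar elliptic operator of second order on a compact manifold, so it has index zero. Being injective, it is invertible.

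Let $w_0=L^{-1}g$. Then $\|w_0\|_{2,\alpha}\le C$. At a minimum point of $w_0$ we have $qw_0\ge g\ge1$, and $0\le q\le1$, so $w_0\ge1$ everywhere. We shall look for the unknown in the closed ball
\[
\mathcal B=\{w\in C^{2,\alpha}(Y,\mathbb R):\ \|w-w_0\|_{2,\alpha}\le1/2\}.
\]
On $\mathcal B$ we have $w\ge1/2$. Hence $w\mapsto\sqrt w$ is bounded and Lipschitz from $\mathcal B$ to $C^{2,\alpha}$, with constants $C$.

\subsubsection*{Step 3: the ansatz}
This is where $n\ge3$ is used. On each $B_2(x_k)$ put $t=\delta^{-2}(z_3+\bar z_3)$ and
\[
\beta=(n-1)(n-2)\,\chi\,\big(e^{it}\,i\,dz_1\wedge d\bar z_2+e^{-it}\,i\,dz_2\wedge d\bar z_1\big)\wedge\omega_0^{n-3}.
\]
This is a real $(n-2,n-2)$-form. From the definition of $A$, in the frame $dz_1,\dots,dz_n$,
\[
W:=-A_{\omega_0}(i\,dz_3\wedge d\bar z_3\wedge\beta)=\chi\begin{pmatrix}0&e^{it}\\ e^{-it}&0\end{pmatrix}\oplus0_{n-2}.
\]
Extend $\beta$ and $W$ by zero to $Y$. Then
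\begin{equation}\label{traces}
\tr W=0,\qquad \tfrac12\tr W^2=q.
\end{equation}
For $w\in\mathcal B$ define
\[
\gamma(w)=\delta^2\,w\,\omega^{n-2}+\delta^5\sqrt w\,\beta.
\]
Since $\ddb e^{\pm it}=-\delta^{-4}e^{\pm it}\,i\,dz_3\wedge d\bar z_3$, the Leibniz rule gives
\begin{equation}\label{expansion}
A(\ddb\gamma(w))=\delta\sqrt w\,W+\delta^2H(w)+\delta^3G(w),\qquad H(w)=A(\ddb w\wedge\omega^{n-2}).
\end{equation}
Here $\delta^3G(w)$ collects three kinds of terms:
\begin{itemize}
\item those of $\delta^2\ddb(w\,\omega^{n-2})$ in which $\omega$ is differentiated, of order $\delta^2\cdot\delta^2$ by \eqref{flat};
\item those of $\delta^5\ddb(\sqrt w\,\beta)$ in which $e^{\pm it}$ is differentiated at most once, of order $\delta^5\cdot\delta^{-2}$;
\item the error from replacing $A_\omega$ by $A_{\omega_0}$ in the leading term, of order $\delta\cdot\delta^2$ by \eqref{flat}.
\end{itemize}
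Thus
\[
G(w)=P_0(w)+e^{it}P_+(\sqrt w)+e^{-it}P_-(\sqrt w),
\]
where $P_0,P_\pm$ are linear differential operators of order at most two whose coefficients have $C^1$ norm at most $C$, and $P_\pm$ are compactly supported in the balls $B_2(x_k)$. The $C^{0,\alpha}$ norm of $e^{\pm it}$ is at most $C\delta^{-2\alpha}$. So $\sqrt w\,W$, $H(w)$ and $G(w)$, as maps from $\mathcal B$ to $C^{0,\alpha}$, are bounded and Lipschitz with constants $C\delta^{-2\alpha}$.

Now expand the determinant. By \eqref{traces} and \eqref{expansion},
\begin{equation}\label{key}
\begin{aligned}
\det\big(I+A(\ddb\gamma(w))\big)&=1+\delta^2\big(\tr H(w)-\tfrac12w\tr W^2\big)+\delta^3R(w)\\
&=1-\delta^2Lw+\delta^3R(w),
\end{aligned}
\end{equation}
where $R(w)$ is a polynomial of degree at most $n$ in the entries of $\sqrt w\,W$, $H(w)$ and $G(w)$, with coefficients bounded by $C$. It is real, because the other terms of \eqref{key} are. As $C^{0,\alpha}$ is a Banach algebra and $2n\alpha=1/2$, for $w,w'\in\mathcal B$ we get
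\begin{equation}\label{remainder}
\|R(w)\|_{0,\alpha}\le C\delta^{-1/2},\qquad \|R(w)-R(w')\|_{0,\alpha}\le C\delta^{-1/2}\|w-w'\|_{2,\alpha}.
\end{equation}

\subsubsection*{Step 4: the fixed point}
By \eqref{key}, the determinant equals $1-\delta^2g$ exactly when $Lw=g+\delta R(w)$, that is, when
\[
w=w_0+\delta L^{-1}R(w).
\]
By \eqref{inverse} and \eqref{remainder}, the last term is bounded and Lipschitz on $\mathcal B$ with constants $C\delta^{1/2}$. For small $\delta$ the right-hand side is therefore a contraction of $\mathcal B$ into itself. Let $w$ be its fixed point. By \eqref{expansion}, $|A(\ddb\gamma(w))|\le C\delta$ pointwise, so $I+A(\ddb\gamma(w))>0$.

It remains to check that $w$ is smooth. The equation it solves has the form $F(x,w,Dw,D^2w)=0$, with $F$ smooth on $\{w>0\}$. Its linearization at $w$ has principal part
\[
v\longmapsto\delta^2\tr\Big(Q\,A\big(\ddb v\wedge(\omega^{n-2}+\tfrac12\delta^3w^{-1/2}\beta)\big)\Big),
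\]
where $Q$ is the adjugate of $I+A(\ddb\gamma(w))$. Since $|Q-I|\le C\delta$, the coefficients differ from those of $\delta^2\Delta$ by at most $C\delta^3$, so the equation is elliptic at $w$. A $C^2$ solution of a smooth equation which is elliptic at that solution is smooth \cite[Lemma 17.16]{GT}. Hence $\gamma=\gamma(w)$ has all the required properties. \qed

\subsection{Proof of the Theorem}
Let $\nu=p^*\tilde\omega^3$ on $M\setminus E$. In any holomorphic chart of $M$, the logarithm $\ell$ of its density is pluriharmonic off $E$, because $\tilde\omega$ is Ricci-flat. Since $E$ has codimension two, the holomorphic form $\partial\ell$ extends across $E$ by Hartogs' theorem, and then so does $\ell$. Thus $\nu$ is a smooth positive volume form on $M$ with zero Ricci form. (Given a holomorphic volume form $\Omega$ on $M$, it is a constant multiple of $i\Omega\wedge\overline\Omega$.)

Take $\omega=\omega_\varepsilon$ from Proposition \ref{initial}, and a constant $c>0$ with $c\nu<\omega^3$ on $M$. Proposition \ref{volume}, applied with $f=\log(\omega^3/c\nu)$, gives a Hermitian metric $\hat\omega$ with
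\[
\hat\omega^2=\theta^2+\ddb(\varepsilon\gamma_0+\gamma),\qquad \hat\omega^3=c\nu.
\]
The first identity and \eqref{class} show that $\hat\omega$ is balanced and that $[\hat\omega^2]=[\omega^2]=[p^*\tilde\omega^2]$. The second shows that $\hat\omega$ is Chern-Ricci flat. Finally $\omega_\varepsilon^2\to\theta^2\ge0$ smoothly as $\varepsilon\to0$, so the class is nef. \qed

\begin{remark}
Let $(Y,\omega)$ be any compact balanced manifold of dimension $n\ge3$ with $c_1^{BC}(Y)=0$. It has a volume form with zero Ricci form, so the last paragraph produces a Chern-Ricci flat balanced metric in the class $[\omega^{n-1}]$. This is the statement of \cite[Conjecture 4.1]{T} in these dimensions.
\end{remark}

\begin{remark}
A holomorphic volume form $\Omega$ on $M$ has constant $\hat\omega$-norm, so $d(|\Omega|_{\hat\omega}\,\hat\omega^2)=0$, which is the conformally balanced equation. Beyond the statement of the Theorem, the gluing in \cite{GS1} shows that its particular solutions are close to $\tilde\omega$ away from $E$ and to a rescaled Candelas-de la Ossa metric near $E$. We make no such claim for the metrics constructed here.
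\end{remark}

\end{document}
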